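\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Rc}{\mathbf{Rc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Limits of first Betti number rigidity]{Failure of Bochner's inequality modulo two and the size of the Colding--Gromov gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the theorems of Bochner, Gromov and Colding, a closed $n$-manifold of almost non-negative Ricci curvature has first Betti number at most $n$, and only the torus attains this value. We show that both assertions are false with coefficients in $\F_2$, even under positive Ricci curvature. In every dimension $n\ge13$ there is a closed manifold with positive Ricci curvature and fundamental group $\Z_2^r$ with $r>n$, and one can take $r=2n-O(\log n)$. For real coefficients we determine the size of the Colding--Gromov gap up to a subpolynomial factor: it is $n^{-1+o(1)}$. The first result rests on a procedure that turns an isometric action which is free in codimension two into a free action, at the cost of three dimensions. The second rests on an entropy criterion for a harmonic form to have no zeros.
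\end{abstract}

\tableofcontents

\section{Introduction}

Bochner \cite{Bochner} proved that a closed $n$-manifold with non-negative Ricci curvature satisfies $b_1(M)\le n$. Equality characterizes flat tori. Gromov \cite{GLP} and Gallot \cite{Gallot} showed that the inequality survives when the diameter is one and the Ricci curvature is allowed to be slightly negative. Gromov conjectured that equality still forces a torus, and this was proved by Colding \cite{Colding} and Cheeger--Colding \cite{ChCo}; see also \cite{ZZ}.

The Colding--Gromov theorem has since become the model for a series of results on collapsing. Huang and Wang \cite{HW} showed that if $M^m$ has Ricci curvature bounded below and is close enough to a manifold $N^k$ of bounded geometry, then $b_1(M)-b_1(N)\le m-k$, and that equality makes $M$ a torus bundle over $N$. Zamora \cite{Zamora} extended the inequality to singular limits, and further fibration theorems are given in \cite{HHWZ, PWW}.

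Two questions about the model theorem lie behind all of this work. Does it hold over every coefficient field? And how much negative curvature does it tolerate? We write $b_1(M;\F_p)=\dim H^1(M;\F_p)$ and $\Z_2=\Z/2\Z$. Our main result answers the first question.

\begin{theorem}[Failure of Bochner's inequality modulo two]\label{thm: main}
For every $n\ge6$ there is a closed $n$-dimensional Riemannian manifold $M$ with $\Rc>0$ and
\[
\pi_1(M)\cong\Z_2^{\,r},\qquad r=2n-7-\lceil\log_2(2n-7)\rceil .
\]
In particular $b_1(M;\F_2)>n$ for every $n\ge13$, and $b_1(M;\F_2)/n\to2$ as $n\to\infty$.
\end{theorem}

\begin{remark}
For $n=11$ and $n=12$ the formula gives $r=n$. So the equality $b_1(M;\F_2)=n$ is compatible with a finite fundamental group, and the rigidity statement fails together with the inequality.
\end{remark}

Gromov \cite{Gromov81} bounded the Betti numbers of non-negatively curved manifolds over all fields, and asked whether the torus is extremal. Under positive Ricci curvature the higher Betti numbers are unbounded, by Sha and Yang \cite{SY}, so only degree one remains. Here Kapovitch and Wilking \cite{KW}, following Fukaya and Yamaguchi \cite{FY}, proved that almost non-negative Ricci curvature gives a nilpotent subgroup of $\pi_1(M)$ with $n$ generators and index at most $C(n)$. Hence $b_1(M;\F_p)$ is bounded in terms of $n$ for all $p$, and $b_1(M;\F_p)\le n$ for $p>C(n)$. Theorem~\ref{thm: main} shows that a restriction on $p$ is necessary. We know of no earlier example, for any prime, that exceeds the value of the torus.

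Taking the product of $N$ with a small copy of one of these manifolds, we see that the theorem of Huang and Wang also depends on the coefficients.

\begin{corollary}
Let $N$ be any closed Riemannian $k$-manifold and let $m\ge k+13$. There is a closed $m$-manifold $M$ that collapses to $N$ with Ricci curvature uniformly bounded below, such that $b_1(M;\F_2)-b_1(N;\F_2)>m-k$.
\end{corollary}

We turn to the second question. Let $\delta_G(n)$ be the supremum of all $\delta$ with the following property: every closed $n$-manifold with diameter at most $1$ and $\Rc\ge-\delta g$ has $b_1(M)\le n$, and is diffeomorphic to $\mathbb{T}^n$ if equality holds. The Colding--Gromov theorem says that $\delta_G(n)>0$. We are not aware of an explicit lower bound in the literature.

\begin{theorem}[Size of the gap]\label{thm: gap}
There is a universal constant $c>0$ such that
\[
\delta_G(n)\ \ge\ \frac{c}{n(\log n)^2}\qquad\text{for all } n\ge2 .
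\]
For every $\alpha<1$ we have $\delta_G(n)\le n^{-\alpha}$ once $n$ is large. Thus $\delta_G(n)=n^{-1+o(1)}$.
\end{theorem}

Each theorem has one main technical input. To state the first, we define for a function $V$ and $a\in(0,\infty]$ the Bakry--\'Emery tensor
\[
\Rc^a_V\ :=\ \Rc+\nabla^2V-\tfrac1a\,dV\otimes dV .
\]
We call $V$ the \emph{potential}. The case $V=0$ of the next theorem concerns ordinary Ricci curvature.

\begin{theorem}[Removing fixed points]\label{thm: free}
Let a finite group $G$ act isometrically on a closed simply connected manifold $Y$ of dimension $m\ge3$. Assume that $\Rc^a_V>0$ for a $G$-invariant potential $V$ and some $a<2$. Assume also that the fixed set of each non-trivial element is empty or has codimension at least three everywhere. Then there is a closed $(m+1)$-manifold $B$ with $\pi_1(B)\cong G$ such that $B\times\mathbb{S}^2$ and $B\times\mathbb{RP}^2$ admit metrics with $\Rc>0$.
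\end{theorem}

The number of added dimensions does not depend on how the fixed sets intersect. For example, the diagonal action on $\mathbb{S}^{3d-1}$ shows that every finite subgroup of $O(d)$, $d\ge2$, is the fundamental group of a closed $(3d+2)$-manifold with $\Rc>0$.

The construction descends from the surgeries of Sha--Yang \cite{SY} and Anderson \cite{Anderson}, and from their weighted versions in \cite{HNW, RT}. In particular, necks carrying a weight of arbitrarily small dimension appear in the work of Reiser \cite{Reiser} and Reiser--Tripaldi \cite{RT}. What we add is a way to cut such necks along all strata of a group action, and then to close them all with a single circle.

For the second input, let $p_t(x,y)$ and $P_t$ be the heat kernel and heat semigroup of the universal cover $\widetilde M$ of a closed $n$-manifold. The Nash entropy is
\[
\N_t(x)\ :=\ -\int p_t(x,y)\log p_t(x,y)\,dy-\frac n2\log(4\pi et).
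\]

\begin{theorem}[Zeros of harmonic forms]\label{thm: zeros}
There are universal constants $K>4$ and $\eps_0\in(0,\frac1{10})$ with the following property. Let $M^n$ be closed with $\Rc\ge-\kappa g$, where $\kappa\ge0$. Let $x\in\widetilde M$ and $T>0$ satisfy $n\kappa T\le\eps_0$ and $\N_T(x)\ge-\eps_0$. Let $\omega$ be the lift of a non-zero harmonic $1$-form, and put $Q(t):=e^{2\kappa t}P_t|\omega|^2(x)$. If $Q(T/2)\le2Q(T/(2K))$, then $\omega(x)\ne0$.
\end{theorem}

This plays the role that Ricci flow smoothing plays in \cite{HW}. It is a heat kernel form of the transformation theorem of Cheeger, Jiang and Naber \cite{CJN}. That theorem has been used, with constants depending on $n$, to construct diffeomorphisms and fibrations in \cite{WZ, HH, HHWZ}. The relation between Nash entropy and Fisher information that we use is found in the work of Bamler \cite{Bamler}, Ge \cite{Ge} and Chow--Koirala \cite{CK}.

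In \S2 we fix notation and outline the arguments. We construct the necks in \S3 and prove Theorems~\ref{thm: free} and \ref{thm: main} in \S4. Theorem~\ref{thm: zeros} is proved in \S5 and Theorem~\ref{thm: gap} in \S6; these two sections do not depend on \S3 or \S4. Open questions are collected in \S7.

\section{Background and preliminary discussion}

\subsection{A precursor for orbifolds}
The reflections of $\R^2$ in the coordinate axes generate an action of $\Z_2^2$ on the circle. Hence $\Z_2^{2n}$ acts on the flat $n$-torus, with a cube as quotient. So the value $2n$ does occur for orbifolds, and the obstacle to a manifold example is the presence of fixed points. Mirrors have codimension one and cannot be removed by surgery. However, a Hamming code selects a subgroup of corank about $\log_2n$ in which every non-trivial element involves at least three reflections. Its fixed sets have codimension at least three, and it has lost almost none of the rank.

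\subsection{Weighted Ricci curvature}
The tensor $\Rc^a_V$ is non-decreasing in $a$. In dimension $m\ge3$, let $g'=e^{2\phi}g$ and $V'=V+(m-2)\phi$. The conformal change formulas for the Ricci tensor and the Hessian give
\begin{equation}\label{eqn: conformal}
\Rc^\infty_{g',V'}=\Rc^\infty_{g,V}-\big(\Delta\phi-\langle\nabla V,\nabla\phi\rangle\big)g-(m-2)\,d\phi\otimes d\phi-d\phi\otimes dV-dV\otimes d\phi .
\end{equation}
Since $\frac{(u+v)^2}{a+a_1}\le\frac{u^2}{a}+\frac{v^2}{a_1}$, it follows that
\begin{equation}\label{eqn: conformal2}
\Rc^{a+a_1}_{g',V'}\ \ge\ \Rc^a_{g,V}-\big(\Delta\phi+3|\nabla V||\nabla\phi|+C_1|\nabla\phi|^2\big)g,\qquad C_1:=m-2+\frac{(m-2)^2}{a_1}.
\end{equation}

If $(F,g_F)$ has dimension $j$, then the Ricci tensor of $g+e^{-2V/j}g_F$ has no mixed terms. Its horizontal and vertical parts are
\begin{equation}\label{eqn: warped}
\Rc^j_V\qquad\text{and}\qquad \Rc_{g_F}+\tfrac1j\big(\Delta V-|\nabla V|^2\big)e^{-2V/j}g_F .
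\end{equation}
So if a closed manifold has $\Rc^2_V>0$, its products with a small $\mathbb{S}^2$ or $\mathbb{RP}^2$ admit $\Rc>0$, as observed by Lott \cite{Lott}.

\subsection{Outlining the proofs}
For Theorem~\ref{thm: free} we remove the singular strata one at a time, starting with the deepest. Each removal creates a totally geodesic boundary face. It does not change the dimension, and it increases the parameter $a$ by as little as we please. We end with a manifold with corners on which $G$ acts freely. One circle closes it up, and one surface absorbs the potential. The same two operations, applied to a finite orbit, produce positively curved substitutes for the torus of \S2.1.

For Theorem~\ref{thm: gap} we show that $b_1(M)=n$ forces the Nash entropy of $\widetilde M$ to be small at every point, at a time of order $\log n$. By Theorem~\ref{thm: zeros} the Albanese map is then a covering. For the upper bound we blow up a point in a torus of fixed dimension, using a potential, and spread that potential over a torus fiber of large dimension.

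\section{Excision in codimension at least three}

\subsection{The model neck}
\begin{lemma}\label{lem: neck}
Let $q\ge3$, $l\ge0$, $m=q+l$ and $a_1>0$. Let $0<\phi_0\le1/(2C_1)$, with $C_1$ as in \eqref{eqn: conformal2}. There are smooth functions $b,h>0$ and $U$ on a half-line $[s_0,\infty)$ such that:
\begin{enumerate}
\item the metric $ds^2+b^2g_{\mathbb{S}^{q-1}}+h^2g_{\R^l}$ has $\Rc^{a_1}_U>0$;
\item $b$ and $h$ extend smoothly to even functions of $s-s_0$;
\item after a change of radial variable, the end of this space is the region $\{r\ge1\}$ of $\R^q\times\R^l$ with metric $e^{2\phi}g_{Euc}$ and potential $U=(m-2)\phi$. Here $r$ is the distance to $\{0\}\times\R^l$ and $\phi=\phi_0r^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=b'/b$, $y=h'/h$ and $\Theta=(q-1)x+ly-U'$. By the warped product formulas, (1) follows from
\begin{align}
-\Theta'-(q-1)x^2-ly^2-(U')^2/a_1&>0,\label{eqn: R}\\
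-x'-x\Theta+(q-2)b^{-2}&>0,\label{eqn: S}\\
-y'-y\Theta&>0.\label{eqn: F}
\end{align}
These are the radial, spherical and flat components of $\Rc^{a_1}_U$. If $l=0$, we ignore $h$, $y$ and \eqref{eqn: F}. We first build a piecewise smooth solution in which $x$, $y$ and $\Theta$ can only jump downward.

\emph{Outer piece.} Take the space in (3). We have $-\Delta\phi\ge\phi/(4r^2)$ and $|\nabla\phi|^2=\phi^2/(4r^2)$. So \eqref{eqn: conformal} gives $\Rc^{a_1}_U>0$ for $r\ge\frac12$. With $u:=\phi_0/2$, the values at $r=1$ are
\begin{equation}\label{eqn: outer}
bx=1-u,\qquad by=-u,\qquad b\Theta=q-1-u .
\end{equation}

\emph{Middle piece.} Fix $\lambda\in(1-\frac u{q-1},1)$. Choose $\beta\in(0,1)$ small, and then $\gamma\in(0,1)$ small, so that
\[
(q-1)\gamma(1+\gamma)<a_1\beta(1-\beta),\qquad (1+\gamma)(\gamma+a_1\beta)<1-\lambda^2 .
\]
For small $\sigma>0$ put $b=\sigma s^{1+\gamma}$, $U=-a_1\beta\log s$ and $y=0$ on $[1,s_1]$, where $s_1$ is defined by $b'(s_1)=\lambda$. The first condition gives \eqref{eqn: R}. The left side of \eqref{eqn: S} equals
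\[
(q-2)\big(1-(b')^2\big)b^{-2}-(1+\gamma)(\gamma+a_1\beta)s^{-2}.
\]
It is positive because $b'\le\lambda$ and $b\le s$. Note that $x$ and $\Theta$ do not depend on $\sigma$.

\emph{Inner piece.} On $[s_0,1]$, with $s_0=1-\eta$, put
\[
x=2(s-s_0)/\eta,\qquad y=0,\qquad \Theta=\Theta(1+)+1+(1-s)/\eta .
\]
These functions are bounded independently of $\eta$, and $-\Theta'=1/\eta$. So \eqref{eqn: R} holds for small $\eta$. Fix such an $\eta$, and determine $b$ by $b'=xb$ and $b(1)=\sigma$. Then $b\le\sigma$, so \eqref{eqn: S} holds for small $\sigma$. Fix such a $\sigma$. Both $x$ and $\Theta$ jump strictly downward at $s=1$.

\emph{The flat directions.} On $[s_0,s_1]$ replace $y=0$ by $y=-t\sinh(\Lambda(s-s_0))$, where $\Lambda>\sup|\Theta|$. Keep $x$ and $\Theta$ unchanged. Then \eqref{eqn: F} holds and \eqref{eqn: S} is unaffected, while \eqref{eqn: R} persists for small $t>0$. Since $x$ and $y$ are odd about $s_0$, property (2) holds.

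Now rescale these two pieces so that $b(s_1)$ equals the value of $b$ at $r=1$, and attach the outer piece. At $s_1$ the inner values are $bx=\lambda$, $by=O(t)$ and $b\Theta>(q-1)\lambda$. By \eqref{eqn: outer}, all three jump strictly downward if $t$ is small.

\emph{Smoothing.} At each of the two break points, extend both sides smoothly as $v_\pm=(x_\pm,y_\pm,\Theta_\pm)$. On an interval of length $\eta'$ ending at the break point, use $(1-\chi)v_-+\chi v_+$. Here $\chi$ is a smooth step function with $\chi'\ge\chi(1-\chi)/\eta'$; for instance, rescale $(1+e^{1/s-1/(1-s)})^{-1}$ from $[0,1]$. Recover $b$, $h$ and $U$ by integrating from the outer end. This changes $b$ by a factor $1+O(\eta')$, which is harmless because the inequalities are strict on a compact interval.

In each inequality, the interpolation creates an error $O(\chi(1-\chi))$ in the nonlinear terms. A strict downward jump of the differentiated quantity adds at least $c\chi'$, which dominates the error for small $\eta'$. The only quantity without a strict jump is $y$ at the first break point. There $y_+=y_-$ and \eqref{eqn: F} is affine in $\Theta$, so no error arises.
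\end{proof}

\subsection{Transplanting the neck}
Let $G$ be a finite group. Consider a closed Riemannian manifold $W$ with an isometric action of $G\times\Z_2^j$, where $j\ge0$, and let $\tau_1,\dots,\tau_j$ be the generators of $\Z_2^j$. Suppose that $\rho_1,\dots,\rho_j$ are smooth $G$-invariant functions such that:
\begin{itemize}
\item $\rho_i$ is odd under $\tau_i$ and even under the other generators;
\item $0$ is a regular value of $\rho_i$, and $\tau_i$ fixes $\{\rho_i=0\}$ pointwise.
\end{itemize}
We call $\Omega:=\{\rho_1\ge0,\dots,\rho_j\ge0\}$ a \emph{$G$-chamber}. Its faces $\{\rho_i=0\}$ are totally geodesic and meet orthogonally. A potential on $\Omega$ is a $G$-invariant function that is smooth up to the boundary. It is not required to extend evenly across the faces.

\begin{proposition}[Excision]\label{prop: excision}
Let $\Omega\subset W$ be a $G$-chamber with $\Rc^a_V>0$. Let $Z\subset W$ be a closed $G\times\Z_2^j$-invariant submanifold whose components have codimension at least three. Assume that $\nabla\rho_i$ is tangent to $Z$ along $Z\cap\{\rho_i=0\}$ for each $i$. Then for every $a_1>0$, the complement in $\Omega$ of a small open tubular neighborhood of $Z$ is equivariantly diffeomorphic to a $G$-chamber $\Omega'$ with $\Rc^{a+a_1}_{V'}>0$ for some potential $V'$.
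\end{proposition}

\begin{proof}
The construction takes place in a tube around $Z$, so we may treat each codimension $q$ separately. Let $\varrho$ be the distance to $Z$, and take $\phi_0,b,h,U$ from Lemma~\ref{lem: neck}. The neck will be inserted at a small scale $\ell$.

\emph{The region $\varrho\ge\ell$.} Put $\phi=\phi_0(\ell/\varrho)^{1/2}\chi(\varrho)$, where $\chi=1$ on $[0,\varrho_1]$ and $\chi=0$ beyond $2\varrho_1$. Use the metric $e^{2\phi}g$ and the potential $V+(m-2)\phi$. Since $\Delta\varrho=(q-1)/\varrho+O(1)$, on $\{\ell\le\varrho\le\varrho_1\}$ we have
\[
\Delta\phi+3|\nabla V||\nabla\phi|+C_1|\nabla\phi|^2\ \le\ \frac{\phi}{\varrho^2}\Big(-\frac14+C\varrho+\frac18\Big),
\]
with $C$ independent of $\ell$. Fix $\varrho_1$ so that this is negative. On $\{\varrho\ge\varrho_1\}$ the left side is $O(\ell^{1/2})$. By \eqref{eqn: conformal2}, $\Rc^{a+a_1}>0$ on $\Omega\cap\{\varrho\ge\ell\}$ when $\ell$ is small.

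\emph{The neck.} Let $S$ be the unit normal bundle of $Z$, and let $g_\varrho$ be the pull-back of $g$ under $\theta\mapsto\exp(\varrho\theta)$. Write $g_\varrho=g^{\mathcal V}_\varrho+g^{\mathcal H}_\varrho$ according to the fibers of $S\to Z$ and their $g_\varrho$-orthogonal complement. Extend the model coordinate $r=r(s)$ from $\{r\ge1\}$ to a smooth function on $[s_0,\infty)$, constant near $s_0$, whose new values lie in $[\frac12,1]$. Let $r(s_2)=2$ and $\pi(s,\theta):=\exp(\ell r(s)\theta)$. On $[s_0,s_2]\times S$ put
\[
g'=\ell^2ds^2+\frac{b^2}{r^2}\,g^{\mathcal V}_{\ell r}+h^2g^{\mathcal H}_{\ell r},\qquad V'=V\circ\pi+U(s),
\]
where $V'$ is defined over $\Omega$. By the Gauss lemma and Lemma~\ref{lem: neck}(3), $\pi$ identifies these data on $\{1\le r\le2\}$ with those of the first region.

Use Fermi coordinates centered at a point of $Z$ and rescale by $\ell^{-1}$. As $\ell\to0$, the metric $\ell^{-2}g$ converges smoothly on compact sets to the Euclidean metric, and the derivatives of $V$ tend to zero. The convergence is uniform in the chosen point. Hence $\ell^{-2}g'$ and $V'$ converge, the latter up to a constant, to the model of Lemma~\ref{lem: neck} on $[s_0,s_2]$. The model has $\Rc^{a_1}_U>0$, so $\Rc^{a+a_1}_{V'}>0$ on the neck for small $\ell$.

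\emph{The new chamber.} The metric $g'$ is $G\times\Z_2^j$-invariant. By Lemma~\ref{lem: neck}(2), it is smooth on the double $W'$ along $\{s=s_0\}$. Let $\tau_{j+1}$ exchange the two halves, and let $\rho_{j+1}$ be an odd function of $s-s_0$ that equals $s-s_0$ near the fold and is a positive constant beyond a short collar in the first half. Extend each old $\rho_i$ by $\rho_i\circ\pi$.

At a point of $Z\cap\{\rho_i=0\}$, the reflection $\tau_i$ acts trivially on the normal space of $Z$. So on the neck, the zero set of $\rho_i\circ\pi$ is the part lying over $Z\cap\{\rho_i=0\}$. It is regular for small $\ell$ and is fixed by $\tau_i$. Thus these data define a chamber $\Omega'$, which is $\Omega$ with a tube removed.
\end{proof}

\section{Free actions and the first Betti number modulo two}

\subsection{Closing a chamber with one circle}
\begin{proposition}\label{prop: closing}
Let $\Omega$ be a simply connected $G$-chamber with non-empty boundary and $\Rc^a_V>0$. Then there is a closed simply connected hypersurface $\Sigma\subset\operatorname{int}\Omega\times\R^2$, invariant under $G\times O(2)$, that carries an invariant metric with $\Rc^a_V>0$.
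\end{proposition}

\begin{proof}
Replace $g$ by $e^{-2t\sum\rho_i}g$ with $t>0$ small. This keeps $\Rc^a_V>0$ and makes every face strictly convex. Next replace $\rho_i$ by $1-e^{-\Lambda\rho_i}$ with $\Lambda$ large. Then $\nabla^2\rho_i\le-cg$ near the $i$-th face. In this proof, $c$ and $C$ are positive constants independent of the parameters $\delta$ and $\eps$ below.

Let $\eta(t)=2e^{4-4/(1-t)}$ for $t<1$ and $\eta(t)=0$ for $t\ge1$. Then $\eta(0)=2$ and $\eta''\ge-\eta'>0$ on $[0,1)$. Put
\[
\Phi:=\sum_i\eta(\rho_i/\delta),\qquad \lambda_i:=-\delta^{-1}\eta'(\rho_i/\delta)\ge0 .
\]
We have $\nabla\Phi=-\sum\lambda_i\nabla\rho_i$ and, for small $\delta$, $\nabla^2\Phi\ge\sum\lambda_i(\delta^{-1}d\rho_i^2+cg)$. The gradients $\nabla\rho_i$ with $\lambda_i\ne0$ are almost orthogonal, so $c\sum\lambda_i\le|\nabla\Phi|\le C\sum\lambda_i$. In particular $\nabla\Phi\ne0$ wherever $\Phi>0$. With $e=\nabla\Phi/|\nabla\Phi|$, the Cauchy--Schwarz inequality gives
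\begin{equation}\label{eqn: Phi}
\nabla^2\Phi\ge c|\nabla\Phi|\,g,\qquad \nabla^2\Phi(e,e)\ge c\,\delta^{-1}|\nabla\Phi| .
\end{equation}
Let $C_2:=1+\sup|\nabla V|$, and fix $\delta$ so that $c\delta^{-1}\ge2C_2$. Define
\[
\Sigma:=\{(y,z)\in\Omega\times\R^2:\ F(y,z)=1\},\qquad F:=\Phi(y)+|z|^2/\eps^2 .
\]
This is a smooth closed hypersurface disjoint from $\partial\Omega\times\R^2$. Write $\nu=(\nu_y,\nu_z)=\nabla F/|\nabla F|$, and let $A=\nabla^2F/|\nabla F|\ge0$ be its second fundamental form. For the induced metric and a tangent vector $u=(u_y,u_z)$, the Gauss equation gives
\begin{equation}\label{eqn: Gauss}
\Rc^a_{\Sigma,V}(u,u)=\Rc^a_V(u_y,u_y)-R(u_y,\nu_y,\nu_y,u_y)+(\tr A-\partial_\nu V)A(u,u)-|Au|^2 .
\end{equation}

Suppose $z\ne0$. By the $O(2)$-symmetry, both $A$ and $\Rc^a_{\Sigma,V}$ split into the circle direction and its orthogonal complement. The principal curvature of the circle direction is $\varkappa=2/(\eps^2|\nabla F|)$. Since $|z|\le\eps$, we have $\varkappa\ge1/(2\eps)$ for small $\eps$. Let $A'$ be the restriction of $A$ to the complement. By \eqref{eqn: Phi},
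\[
A'(u,u)\ge c|\nu_y||u_y|^2+\varkappa|u_z|^2,
\]
and $(\tr A')A'\ge(A')^2$. So for $u$ in the complement and $\eps$ small, \eqref{eqn: Gauss} is at least
\[
c|u_y|^2-C|\nu_y|^2|u_y|^2+\tfrac12\varkappa A'(u,u)\ \ge\ c|u|^2 .
\]

In the circle direction, \eqref{eqn: Gauss} equals $\varkappa(\tr A'-\partial_\nu V)$. Where $\Phi>0$, test $A'$ on the unit vector $(|\nu_z|e,-|\nu_y|z/|z|)$. This gives
\[
\tr A'\ \ge\ 2C_2|\nu_z|^2|\nu_y|+\varkappa|\nu_y|^2\ \ge\ C_2|\nu_y|,
\]
as one sees by considering $|\nu_z|^2\ge\frac12$ and $|\nu_y|^2\ge\frac12$ separately. So the circle component is at least $\varkappa|\nu_y|$. These lower bounds pass to $\{z=0\}$ by continuity. Hence $\Rc^a_{\Sigma,V}>0$, except in the circle direction over $\{\Phi=0\}$, where it vanishes.

Away from $\{z=0\}$, the metric is a warped product $g_1+f^2d\theta^2$ over $\{\Phi<1\}$. Its circle component is $-Lf/f$, where $L=\Delta_{g_1}-\langle\nabla V,\nabla\,\cdot\,\rangle_{g_1}$. Solve $L\psi=-1$ on $\{\Phi<\frac12\}$ with zero boundary values. Multiply $\psi$ by a function of $\Phi$ that equals $1$ near $\{\Phi=0\}$ and vanishes for $\Phi\ge\frac14$. For small $t>0$, replacing $f$ by $f+t\psi$ makes $\Rc^a_{\Sigma,V}$ positive everywhere and preserves the symmetry.

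Finally, $\{\Phi<1\}$ is a deformation of the interior of $\Omega$, by the gradient flow of $\Phi$, so it is simply connected. The set $\Sigma\setminus\{z=0\}\cong\{\Phi<1\}\times\mathbb{S}^1$ is the complement of a submanifold of codimension two. Therefore $\pi_1(\Sigma)$ is generated by the circle, which bounds a small disc near $\{z=0\}$.
\end{proof}

\subsection{Removing all fixed points}
\begin{proof}[Proof of Theorem~\ref{thm: free}]
Regard $Y$ as a $G$-chamber with $j=0$. Suppose that we have a chamber $\Omega\subset W$ on which $G$ does not act freely. Let $H$ be maximal among the stabilizers in $G$, and let $Z\subset W$ be the union of the fixed sets of the conjugates of $H$. By maximality, distinct conjugates have disjoint fixed sets. So $Z$ is a closed invariant submanifold of codimension at least three. Each $\rho_i$ is $G$-invariant, so $\nabla\rho_i$ is tangent to $Z$.

Proposition~\ref{prop: excision} now gives a new chamber with fewer conjugacy classes of stabilizers. Its fixed sets still have codimension at least three. It is still simply connected, since we removed a tube of codimension at least three.

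After finitely many steps, $G$ acts freely. If it acted freely from the start, we excise one orbit, so that the boundary is non-empty in every case. Choose the increments $a_1$ with sum less than $2-a$. The last chamber then has $\Rc^2_V>0$. Let $\Sigma$ be given by Proposition~\ref{prop: closing}. The group $G$ acts freely on $\Sigma$, and $B:=\Sigma/G$ has $\pi_1(B)\cong G$ and $\Rc^2_V>0$. We conclude by \eqref{eqn: warped}.
\end{proof}

\subsection{Two reflections for each dimension}
Say that an isometric action of $\Z_2^N$, with generators $\sigma_1,\dots,\sigma_N$, is \emph{by mirrors} if the following holds at every point. The stabilizer is generated by some of the $\sigma_i$, and these act on the tangent space as reflections in mutually orthogonal hyperplanes.

\begin{lemma}\label{lem: mirrors}
For every $m\ge3$ and $a>0$ there is a closed simply connected Riemannian $m$-manifold with an action of $\Z_2^{2m-2}$ by mirrors and an invariant potential such that $\Rc^a_V>0$.
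\end{lemma}

\begin{proof}
For $m=3$, take the round $\mathbb{S}^3$ with its four coordinate reflections and $V=0$. Suppose that $Y^m$ has been constructed with parameter $a/2$, and let $G=\Z_2^{2m-2}$. Apply Proposition~\ref{prop: excision} to a free orbit, with $a_1=a/2$, and then apply Proposition~\ref{prop: closing}. We obtain a simply connected $\Sigma^{m+1}\subset\Omega\times\R^2$ with $\Rc^a_V>0$.

Add the two coordinate reflections of $\R^2$ to $G$. At a point $(y,z)\in\Sigma$, the stabilizer is generated by those generators that fix $y$ and $z$. Each has a one-dimensional $(-1)$-eigenspace in $T_y\Omega\oplus\R^2$, and these lines are distinct. They are tangent to $\Sigma$ because $F$ is invariant. Distinct eigenlines of commuting reflections are orthogonal for any invariant metric. So the action of $\Z_2^{2m}$ on $\Sigma$ is by mirrors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
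Let $m=n-3$, $N=2m-2=2n-8$ and $d=\lceil\log_2(N+1)\rceil$. Take $Y^m$ from Lemma~\ref{lem: mirrors} with $a=1$. Define a surjection $\Z_2^N\to\Z_2^d$ by sending the generators to distinct non-zero vectors that span $\Z_2^d$. Its kernel $G$ has rank $N-d$ and contains no product of one or two distinct generators.

Thus every non-trivial element of $G$ is a product of at least three distinct generators. At any of its fixed points it acts as a product of at least three orthogonal reflections. So Theorem~\ref{thm: free} applies. The manifold $M=B\times\mathbb{RP}^2$ has dimension $n$, admits $\Rc>0$, and has fundamental group $\Z_2^{N-d+1}$. Finally, $n-7>\lceil\log_2(2n-7)\rceil$ for $n\ge13$.
\end{proof}

\section{Nash entropy and the zeros of harmonic forms}

In this section we prove Theorem~\ref{thm: zeros}. Since $\widetilde M$ has bounded geometry, Gaussian estimates justify the integrations by parts and the differentiations under the integral sign. Let $X_t$ be the diffusion generated by $\Delta$, and let $\E_z$ denote expectation when $X_0=z$. All times satisfy $\kappa t\le\frac1{10}$. Unless stated otherwise, norms of tensors are Hilbert--Schmidt norms.

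\subsection{Heat kernel inequalities}
The bound $\Rc\ge-\kappa g$ implies the local Poincar\'e inequality, its reverse, and local hypercontractivity \cite[\S4.7 and \S5.5]{BGL}:
\begin{gather}
t|\nabla P_tf|^2\ \le\ P_tf^2-(P_tf)^2\ \le\ 3t\,P_t|\nabla f|^2,\label{eqn: Poincare}\\
\big(P_s(P_{t-s}f)^4\big)^{1/2}\le P_tf^2\qquad\text{for }0<s\le t/4 .\label{eqn: hyper}
\end{gather}
Put $I_t(x)=\int|\nabla_y\log p_t(x,y)|^2p_t(x,y)\,dy$. Bochner's formula gives $\partial_tI\le-\frac2nI^2+2\kappa I$, and hence $I_t\le\frac n{2t}+n\kappa$; compare \cite{Ni}. Therefore
\begin{equation}\label{eqn: Nash}
\partial_t\N_t=I_t-\frac n{2t}\le n\kappa,\qquad \lim_{t\to0}\N_t=0 .
\end{equation}

The Fisher information in the other variable is the quadratic form on $T_z\widetilde M$ given by
\[
\mathcal F_t(v,v):=\int(\partial_v\log p_t(z,y))^2p_t(z,y)\,dy=\sup_f\frac{(\partial_vP_tf)^2}{P_tf^2(z)} .
\]
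Put $\mathcal E_t:=n-2t\tr\mathcal F_t$. Since $(\partial_t-\Delta_z)(-p\log p)=|\nabla_zp|^2/p$, we have $(\partial_t-\Delta)\N_t=-\mathcal E_t/(2t)$. Thus for $0<\tau<t$,
\begin{equation}\label{eqn: Duhamel}
P_\tau\N_{t-\tau}-\N_t=\int_0^\tau P_\sigma\mathcal E_{t-\sigma}\,\frac{d\sigma}{2(t-\sigma)} .
\end{equation}

\subsection{Averaged parallel transport}
We identify $1$-forms with vector fields. Let $\vec P_t$ be the semigroup generated by $\Delta-\Rc-\kappa$, where $\Delta$ is the connection Laplacian. Its kernel $\vec p_t(z,y):T_y\widetilde M\to T_z\widetilde M$ is symmetric and has operator norm at most $p_t(z,y)$. Moreover, $\nabla P_tf=e^{\kappa t}\vec P_t\nabla f$. These facts follow from the Weitzenb\"ock and Feynman--Kac formulas; see \cite[Chapter 7]{Hsu}. Define
\[
\Pi_t:=\vec p_t/p_t,\qquad \mathsf d_t:=n-|\Pi_t|^2=\tr(I-\Pi_t^{*}\Pi_t)\ge0 .
\]
Fix $x$, and for $0<\tau<s$ put $\D(\tau,s):=\E_x\,\mathsf d_{s-\tau}(X_\tau,X_s)$.

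\begin{lemma}\label{lem: transport}
The function $\D(\tau,s)$ is non-increasing in $\tau$. For $\tau<s<s'$ we have
\begin{equation}\label{eqn: D}
\D(\tau,s')-\D(\tau,s)\ \ge\ 2\int_s^{s'}\E_x|\nabla_y\Pi_{\sigma-\tau}|^2(X_\tau,X_\sigma)\,d\sigma .
\end{equation}
Moreover, at every point $z$,
\begin{equation}\label{eqn: E}
\mathcal E_t(z)\ \ge\ \frac1t\int_0^t\E_z\,\mathsf d_s(z,X_s)\,ds-3n\kappa t .
\end{equation}
\end{lemma}

\begin{proof}
In either space variable, $\Pi$ satisfies $\partial_t\Pi=\Delta\Pi+2\nabla_{\nabla\log p}\Pi-(\Rc+\kappa)\Pi$. Hence
\[
(\partial_t-\Delta)(p\,\mathsf d)\ \ge\ 2p|\nabla\Pi|^2 .
\]
A non-negative supersolution dominates the heat flow of its earlier values plus the Duhamel integral of its source. Applied in $z$, this gives the monotonicity in $\tau$. Applied in $y$ and integrated over $y$, it gives \eqref{eqn: D}.

Now let $f\in C_c^\infty$ and $f_s=P_{t-s}f$. For each $s\in(0,t)$,
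\[
\partial_vP_tf(z)=e^{\kappa s}\,\E_z\langle\Pi_s(z,X_s)^{*}v,\nabla f_s(X_s)\rangle .
\]
Average over $s$ and apply the Cauchy--Schwarz inequality. Since $2\int_0^tP_s|\nabla f_s|^2ds\le P_tf^2$, we obtain
\[
2t\,\mathcal F_t(v,v)\le\frac{e^{2\kappa t}}t\int_0^t\E_z|\Pi_s(z,X_s)^{*}v|^2ds .
\]
Taking the trace and using $e^{2\kappa t}\le1+3\kappa t$ gives \eqref{eqn: E}.
\end{proof}

\begin{lemma}\label{lem: defect}
If $n\kappa T\le\eps_0$ and $\N_T(x)\ge-\eps_0$, then $\D(\tau,s)\le32\eps_0s/\tau$ for $0<\tau<s\le T/2$.
\end{lemma}

\begin{proof}
Use \eqref{eqn: Duhamel} at $x$ with $t=2s$. By \eqref{eqn: Nash}, its left side is at most $3\eps_0$. By \eqref{eqn: E}, its right side is at least
\[
\int_0^\tau\int_\sigma^{2s}\frac{\D(\sigma,s')}{2(2s-\sigma)^2}\,ds'\,d\sigma-\frac32n\kappa\tau .
\]
Keep only $s'\in[s,2s]$, where $\D(\sigma,s')\ge\D(\tau,s)$ by Lemma~\ref{lem: transport}. This gives $\frac\tau{8s}\D(\tau,s)\le4\eps_0$.
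\end{proof}

\subsection{Passing to smaller scales}
\begin{proof}[Proof of Theorem~\ref{thm: zeros}]
Let $K=4e^{18}$. Put $\xi_t=e^{\kappa t}\omega$, so that $\xi_\tau=\vec P_{s-\tau}\xi_s$ and $Q(t)=P_t|\xi_t|^2(x)$. Bochner's formula gives $Q'(t)\ge2P_t|\nabla\xi_t|^2(x)$. We claim that for $Kt\le T/2$,
\begin{equation}\label{eqn: three}
Q(Kt)\le2Q(t)\quad\Longrightarrow\quad Q(t)\le2Q(t/K).
\end{equation}

Assume the left inequality. Let $\tau=t/K$ and $s\in[t,Kt/4]$. Write $\|\cdot\|_q$ for the $L^q$ norm with respect to $p_s(x,y)\,dy$. Since $|\xi_s|\le P_{Kt-s}|\xi_{Kt}|$, inequality \eqref{eqn: hyper} gives $\|\xi_s\|_4^2\le2Q(t)$.

Put $\lambda=18\sqrt{Q(t)}$ and $\bar\xi=\xi_s\min\{1,\lambda/|\xi_s|\}$. Then $|\nabla\bar\xi|\le|\nabla\xi_s|$ and $|\xi_s-\bar\xi|\le|\xi_s|^2/(4\lambda)$. So replacing $\xi_s$ by $\bar\xi$ changes each of $Q(s)=\|\xi_s\|_2^2$ and $Q(\tau)=P_\tau|\vec P_{s-\tau}\xi_s|^2(x)$ by at most $\|\xi_s\|_4^3/(2\lambda)$.

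For fixed $z$, consider the $T_z\widetilde M$-valued function $\Psi(y)=\Pi_{s-\tau}(z,y)\bar\xi(y)$. Its mean with respect to $p_{s-\tau}(z,y)\,dy$ is $\vec P_{s-\tau}\bar\xi(z)$. It satisfies
\[
|\Psi|^2\ge|\bar\xi|^2-\lambda^2\mathsf d_{s-\tau},\qquad |\nabla\Psi|^2\le2|\nabla\xi_s|^2+2\lambda^2|\nabla_y\Pi_{s-\tau}|^2 .
\]
Apply \eqref{eqn: Poincare} to its components, and average over $z=X_\tau$. We obtain
\[
Q(s)-Q(\tau)\ \le\ 6s\|\nabla\xi_s\|_2^2+\frac{\|\xi_s\|_4^3}{\lambda}+\lambda^2\Big(\D(\tau,s)+6s\,\E_x|\nabla_y\Pi_{s-\tau}|^2(X_\tau,X_s)\Big).
\]

Integrate this against the probability measure $ds/(18s)$ on $[t,Kt/4]$. We have $\int\|\nabla\xi_s\|_2^2\,ds\le Q(t)/2$, so the first term contributes at most $Q(t)/6$. The second term is also at most $Q(t)/6$. By \eqref{eqn: D} and Lemma~\ref{lem: defect}, the last term contributes at most
\[
2\lambda^2\D(\tau,Kt)\le64\cdot18^2K^2\eps_0\,Q(t).
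\]
Choose $\eps_0$ so that this is at most $Q(t)/6$. Since $Q(s)\ge Q(t)$, we get $Q(t)-Q(t/K)\le Q(t)/2$, which proves \eqref{eqn: three}.

Iterating from $t_0=T/(2K)$ gives $Q(K^{-j}t_0)\ge2^{-j}Q(t_0)>0$ for all $j$. If $\omega(x)=0$, then $Q(t)=O(t)$ as $t\to0$. This is impossible because $K>2$.
\end{proof}

\section{The size of the gap}

\subsection{The lower bound}
In this subsection $C$ denotes universal constants. Let $M^n$ have diameter at most $1$ and $\Rc\ge-\kappa g$, with $0<\kappa\le\frac1{10}$. Let $\mu$ be its normalized volume measure and $\bar p_t$ its heat kernel with respect to $\mu$. We identify functions on $M$ with their lifts.

Wang's Harnack inequality \cite{Wang} states that
\[
(P_1f)^2(x)\le\exp\Big(\frac{\kappa\,d(x,y)^2}{1-e^{-2\kappa}}\Big)P_1f^2(y).
\]
Integrating in $y$ gives $\|P_1\|^2_{L^2\to L^\infty}\le2$, so $\bar p_2\le2$. By \eqref{eqn: Poincare}, $|\nabla P_tf|\le\osc f/(2\sqrt t)$ for $t\le1$, so $\osc P_1f\le\frac12\osc f$. Hence $|\bar p_t-1|\le2^{4-t}$ for $t\ge2$.

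Let $c_1>0$ be a small universal constant, to be fixed at the end, and put
\[
\eps=\frac{c_1}{\log n},\qquad T=L\log n,\qquad \kappa=\frac{\eps}{nT}.
\]
Choose $L$, depending only on $c_1$, so large that $T\ge2K$ and
\begin{equation}\label{eqn: mixing}
|\bar p_t-1|\le\eps n^{-4}\qquad\text{for }t\ge T/K .
\end{equation}
We will show that $\delta_G(n)\ge\kappa=c_1/(Ln\log^2n)$.

\medskip\noindent\emph{Step 1: the Gram matrix.}
Let $\omega_1,\dots,\omega_{b_1}$ be an $L^2(\mu)$-orthonormal basis of the harmonic $1$-forms, and let $A=(\langle\omega_i,\omega_j\rangle)$. Every harmonic form satisfies $|\omega|^2\le e^{2\kappa T}P_T|\omega|^2$. So \eqref{eqn: mixing} gives
\begin{equation}\label{eqn: A}
A\le(1+3\eps/n)I .
\end{equation}
Since $A$ has rank at most $n$, we get $b_1(M)=\int\tr A\,d\mu\le n+3\eps$. Thus $b_1(M)\le n$.

From now on assume $b_1(M)=n$. Let $u:\widetilde M\to\R^n$ be the harmonic map with $du_i=\omega_i$, and put $f:=n-\tr A$. Then $-3\eps\le f\le n$ and $\int f\,d\mu=0$, so $\int|f|\,d\mu\le6\eps$. Put $\psi:=\int_0^\infty P_tf\,dt$. It has mean zero and solves $\Delta\psi=-f$. The oscillation estimates above give $|\psi|+|\nabla\psi|\le Cn$.

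\medskip\noindent\emph{Step 2: $|\psi|\le C\eps T$.}
The lower bound follows from $\psi=\int_0^TP_tf\,dt+P_T\psi$ and \eqref{eqn: mixing}. For the upper bound, fix $x$ and normalize $u(x)=0$. The function $F=\frac12|u|^2-\psi$ has $\Delta F=n$, so $\Delta|\nabla F|^2\ge2n-2\kappa|\nabla F|^2$. Therefore
\begin{equation}\label{eqn: lowerF}
P_{2T}|\nabla F|^2(x)\ \ge\ 4nTe^{-4\kappa T}\ \ge\ 4nT-16\eps T .
\end{equation}
On the other hand,
\[
|\nabla F|^2=\langle Au,u\rangle-2\langle u,Y\rangle+|\nabla\psi|^2,\qquad Y:=du(\nabla\psi).
\]
We estimate the three terms in turn. First, $P_{2T}|u|^2(x)=4nT-2\psi(x)+2P_{2T}\psi(x)$ and $P_t|u|^2(x)\le Cnt$. With \eqref{eqn: mixing} and \eqref{eqn: A} this gives
\[
P_{2T}\langle Au,u\rangle(x)\le4nT-2\psi(x)+C\eps T .
\]

Next, $Y$ has mean zero because the $\omega_i$ are coclosed, and $|Y|\le Cn$. By the Markov property,
\[
P_{2T}\langle u,Y\rangle=P_T\langle u,P_TY\rangle+P_Th,\qquad h(z):=\E_z\langle u(X_T)-u(z),Y(X_T)\rangle .
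\]
The function $h$ descends to $M$, and $|h|\le Cn\sqrt{nT}$. Time reversal of the stationary diffusion on $M$ gives
\[
\int h\,d\mu=-\int\big\langle Y(z),\E_z[u(X_T)-u(z)]\big\rangle\,d\mu(z)=0 .
\]
By \eqref{eqn: mixing}, both terms above have absolute value at most $C\eps T$ at $x$.

Finally, $P_{2T}|\nabla\psi|^2\le2\int f\psi\,d\mu\le12\eps\max|\psi|$. Comparing with \eqref{eqn: lowerF}, we get $2\psi(x)\le C\eps T+12\eps\max|\psi|$ for all $x$. The claim follows.

\medskip\noindent\emph{Step 3: small entropy at one point.}
Fix $x$ and an invertible matrix $B$. Put $\hat u=B(u-u(x))$ and $\hat A=BAB^{*}$. Expanding $\int|\nabla\log p_t+\nabla\varphi|^2p_t\ge0$ gives $I_t\ge P_t(2\Delta\varphi-|\nabla\varphi|^2)$. With $\varphi=|\hat u|^2/(4t)$ we obtain, at $x$,
\begin{equation}\label{eqn: test}
n-2tI_t\ \le\ n-2P_t\tr\hat A+\frac1{2t}P_t\langle\hat A\hat u,\hat u\rangle .
\end{equation}
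We also have $P_t|\hat u|^2=2\int_0^tP_s\tr\hat A\,ds$ at $x$. For $B=I$, \eqref{eqn: A} and \eqref{eqn: test} give
\begin{equation}\label{eqn: large}
n-2tI_t\le2P_tf+7\eps .
\end{equation}

For small times we normalize differently. The set $M_0=\{f\le\frac14\}$ has measure at least $\frac12$. On it, $A\ge\frac12I$ by \eqref{eqn: A}. For $x\in M_0$ take $B=A(x)^{-1/2}$, and put $\vartheta_t(x)^2:=\E_x|A(X_t)-A(x)|^2$. Then $|\hat A-I|\le2|A-A(x)|$ and $\hat A\le3I$. The latter gives $\Delta|\hat u|^4\le Cn|\hat u|^2$, so $P_t|\hat u|^4(x)\le Cn^2t^2$. By the Cauchy--Schwarz inequality, \eqref{eqn: test} becomes
\begin{equation}\label{eqn: small}
n-2tI_t\le Cn\Big(\vartheta_t+\frac1t\int_0^t\vartheta_s\,ds\Big)\qquad\text{on }M_0 .
\end{equation}
By \eqref{eqn: A}, $|\nabla A|^2\le C\sum|\nabla\omega_i|^2$. Bochner's formula gives $\int\sum|\nabla\omega_i|^2d\mu\le n\kappa$. Hence
\[
\int\vartheta_t^2\,d\mu=2\int\langle A,A-P_tA\rangle\,d\mu\le2t\int|\nabla A|^2d\mu\le Cn\kappa t .
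\]
Now $-\N_{2T}=\int_0^{2T}(n-2tI_t)\frac{dt}{2t}$. Use \eqref{eqn: small} for $t\le T/n^2$ and \eqref{eqn: large} for larger $t$. This yields
\[
\int_{M_0}(-\N_{2T})\,d\mu\ \le\ C\sqrt\eps+C\eps\log n\ \le\ C\sqrt{c_1}.
\]
So some point $x_0$ satisfies $-\N_{2T}(x_0)\le C\sqrt{c_1}$.

\medskip\noindent\emph{Step 4: small entropy at every point.}
For $w\in\R^n$, test the supremum defining $\mathcal F_t$ at $z$ with $\langle w,u-u(z)\rangle$. By \eqref{eqn: A}, we get $2t\mathcal F_t(v,v)\ge|du(v)|^2/(1+3\eps/n)$. Together with \eqref{eqn: E}, this shows that
\[
-6\eps\le\mathcal E_t\le f+3\eps\qquad\text{for }t\le2T .
\]
By Step 2, $\int_0^TP_\sigma f\,d\sigma=\psi-P_T\psi\le C\eps T$. So \eqref{eqn: Duhamel} gives $|P_T\N_T-\N_{2T}|\le C\eps$ everywhere.

The function $\eps-\N_T$ on $M$ is non-negative by \eqref{eqn: Nash}. By \eqref{eqn: mixing}, the values of $P_T(\eps-\N_T)$ at any two points differ by a factor of at most two. Comparing with $x_0$, we conclude that $-\N_{2T}(x)\le C\sqrt{c_1}$ for every $x$.

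\medskip\noindent\emph{Step 5: the Albanese map.}
Fix $c_1$ so that $C\sqrt{c_1}\le\eps_0$ and $2\eps\le\eps_0$. Let $\omega$ be any harmonic form of unit norm. By \eqref{eqn: mixing}, at every point we have $Q(T)\le\frac32$ and $Q(T/K)\ge\frac34$. Theorem~\ref{thm: zeros}, applied with $2T$ in place of $T$, shows that $\omega$ has no zeros. Hence $du$ is invertible everywhere. The induced map from $M$ to the quotient of $\R^n$ by the period lattice is therefore a covering, and $M$ is diffeomorphic to $\mathbb{T}^n$. This proves the lower bound in Theorem~\ref{thm: gap}.

\subsection{The upper bound}
We use two known results. Second fundamental forms are taken with respect to the outward normal $\nu$.

The first is due to Perelman \cite{Perelman} for $k=4$ and to Burdick \cite{Burdick} in general. For even $k\ge4$, the complement of a ball in $\mathbb{CP}^{k/2}$ carries a metric with $\Rc>0$ whose boundary is a unit round sphere with $\mathrm{II}\ge c_0>0$.

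The second is the gluing theorem of Reiser and Tripaldi \cite[Theorem A]{RT}. Suppose that two manifolds with $\Rc^\infty_V>0$ are glued along isometric boundary components on which the potentials agree. Suppose that the sum of the two second fundamental forms is non-negative, and that so is the sum of the two weighted mean curvatures $H-\partial_\nu V$. Then the metric and the potential can be smoothed, in an arbitrarily small neighborhood of the seam, so that $\Rc^\infty_V>0$.

Fix an even $k\ge4$, and put $c=\min\{c_0,1\}/8$ and $\gamma=(1-c)(k-2)$. On $\R^k\setminus\{0\}$ take
\[
U=1+|x|^{-\gamma},\qquad g=U^{2/(k-2)}g_{Euc},\qquad V=\log U .
\]
By \eqref{eqn: conformal}, $\Rc^\infty_V\ge-\frac{\Delta U}{(k-2)U}g_{Euc}>0$. Write the metric as $ds^2+b^2g_{\mathbb{S}^{k-1}}$ and put $\theta=|x|^{-\gamma}/U$. Then $b'=1-(1-c)\theta$ and $V'=-\gamma\theta/b$. Keep the exterior of a sphere on which $c':=b'\le2c$. Let $\bar b$ and $-\lambda$ be the values of $b$ and $V'$ on that sphere, so that $0<\lambda\le(k-2)/\bar b$.

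Continue inward by the cone $b=c's$ on $s_0\le s\le s_1:=\bar b/c'$, with $V'=-2\lambda+\lambda s/s_1$. This matches to first order at $s_1$. The radial component of $\Rc^\infty_V$ is $V''>0$. The spherical component is at least $(k-2)(1-c'^2-2c')b^{-2}>0$.

At $s=s_0$ attach Burdick's manifold, scaled by $c's_0$, with constant potential. The sum of the second fundamental forms is at least $(c_0-c')/(c's_0)>0$. The sum of the weighted mean curvatures is at least $(k-1)(c_0-c')/(c's_0)-2\lambda$, which is positive for small $s_0$. Smoothing both seams gives a metric and a potential on $\R^k\#\mathbb{CP}^{k/2}$ with $\Rc^\infty_V>0$. Outside a compact set they are the ones defined by $U$.

Scale this metric by a small factor $\ell$, so that $U=1+(\ell/|x|)^\gamma$. Cut off $U-1$ in the annulus $\frac14\le|x|\le\frac13$, and insert the result into $\R^k/\Z^k$. We get a metric and a potential on $B=\mathbb{T}^k\#\mathbb{CP}^{k/2}$ such that
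\[
\operatorname{diam}B\le C_k,\qquad \Rc^\infty_V\ge-C_k\ell^\gamma g,\qquad |\nabla V|^2+|\Delta V|\le C_k\ell^{-2}.
\]
Let $j=n-k$, and give $M=B\times\mathbb{T}^j$ the warped metric of \eqref{eqn: warped}, with a very small flat fiber. Its diameter is at most $C_k+1$, and $\Rc\ge-C_k(\ell^\gamma+j^{-1}\ell^{-2})$. For large $j$ choose $\ell=j^{-1/(\gamma+2)}$.

We have $b_1(M)=n$ and $b_2(M)=\binom n2+1$, so $M$ is not a torus. After rescaling to unit diameter, we obtain
\[
\delta_G(n)\le C_k\,(n-k)^{-\gamma/(\gamma+2)} .
\]
Since $\gamma\ge(k-2)/2$ and $k$ is arbitrary, the proof of Theorem~\ref{thm: gap} is complete.\qed

\section{Further discussions}

Theorem~\ref{thm: main} uses the prime $2$ in an essential way, since the extra rank comes from reflections. We do not know whether $b_1(M;\F_p)\le n$ holds for all odd primes. Nor do we know whether the factor $2$ is asymptotically optimal for $p=2$. Our construction gives no lower bound on sectional curvature, so it leaves Gromov's question in \cite{Gromov81} open.

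Theorem~\ref{thm: gap} determines the exponent of $\delta_G(n)$ but not its exact order. The examples in \S6.2 have $b_1(M)=n$, so they defeat only the rigidity statement. The inequality $b_1(M)\le n$ alone may tolerate much more negative curvature. It would also be interesting to find the corresponding order, in terms of the dimension, for the parametrized theorem of \cite{HW}.

\begin{thebibliography}{99}
\bibitem{Anderson} M. T. Anderson, Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem, Duke Math. J. 68 (1992).
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{Bamler} R. Bamler, Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.
\bibitem{Bochner} S. Bochner, Vector fields and Ricci curvature, Bull. Amer. Math. Soc. 52 (1946).
\bibitem{Burdick} B. L. Burdick, Ricci-positive metrics on connected sums of projective spaces, Differential Geom. Appl. 62 (2019).
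\bibitem{ChCo} J. Cheeger and T. H. Colding, On the structure of spaces with Ricci curvature bounded below. I, J. Differential Geom. 46 (1997).
\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).
\bibitem{CK} B. Chow and R. Koirala, The Fisher metric of the Ricci flow heat kernel, arXiv:2608.14478.
\bibitem{Colding} T. H. Colding, Ricci curvature and volume convergence, Ann. of Math. 145 (1997).
\bibitem{FY} K. Fukaya and T. Yamaguchi, The fundamental groups of almost non-negatively curved manifolds, Ann. of Math. 136 (1992).
\bibitem{Gallot} S. Gallot, A Sobolev inequality and some geometric applications, in \emph{Spectra of Riemannian manifolds}, Kaigai, Tokyo, 1983.
\bibitem{Ge} J. Ge, Heat kernel geometry and Gromov's volume growth conjecture, arXiv:2608.13553.
\bibitem{Gromov81} M. Gromov, Curvature, diameter and Betti numbers, Comment. Math. Helv. 56 (1981).
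\bibitem{GLP} M. Gromov, \emph{Structures m\'etriques pour les vari\'et\'es riemanniennes}, edited by J. Lafontaine and P. Pansu, CEDIC, Paris, 1981.
\bibitem{Hsu} E. P. Hsu, \emph{Stochastic analysis on manifolds}, Amer. Math. Soc., 2002.
\bibitem{HH} H. Huang and X.-T. Huang, Almost splitting maps, transformation theorems and smooth fibration theorems, arXiv:2207.10029.
\bibitem{HHWZ} H. Huang, X.-T. Huang, J. Wang and X. Zhu, Fibrations, the first Betti number, and almost nonnegative Ricci curvature, arXiv:2605.24380.
\bibitem{HW} S. Huang and B. Wang, Rigidity of the first Betti number via Ricci flow smoothing, arXiv preprint, 2020.
\bibitem{HNW} E. Hupp, A. Naber and K.-H. Wang, Lower Ricci curvature and nonexistence of manifold structure, Geom. Topol. 29 (2025).
\bibitem{KW} V. Kapovitch and B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.
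\bibitem{Lott} J. Lott, Some geometric properties of the Bakry--\'Emery--Ricci tensor, Comment. Math. Helv. 78 (2003).
\bibitem{Ni} L. Ni, The entropy formula for linear heat equation, J. Geom. Anal. 14 (2004).
\bibitem{PWW} X. Peng, B. Wang and Z. Wang, Structure of torus fibration under the first Betti number restriction, arXiv:2605.11552.
\bibitem{Perelman} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in \emph{Comparison geometry}, MSRI Publ. 30, 1997.
\bibitem{Reiser} P. Reiser, Generalized surgery on Riemannian manifolds of positive Ricci curvature, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{RT} P. Reiser and F. Tripaldi, Surgery and positive Bakry--\'Emery Ricci curvature, arXiv:2410.18859.
\bibitem{SY} J.-P. Sha and D. Yang, Positive Ricci curvature on the connected sums of $S^n\times S^m$, J. Differential Geom. 33 (1991).
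\bibitem{WZ} B. Wang and X. Zhao, Canonical diffeomorphisms of manifolds near spheres, arXiv:2109.14803.
\bibitem{Wang} F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, Probab. Theory Related Fields 109 (1997).
\bibitem{Zamora} S. Zamora, First Betti number and collapse, arXiv:2209.12628.
\bibitem{ZZ} S. Zamora and X. Zhu, Topological rigidity of small RCD$(K,N)$ spaces with maximal rank, arXiv:2406.10189.
\end{thebibliography}

\end{document}
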